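\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\newtheorem*{mzero}{Theorem M0}
\newtheorem*{mone}{Theorem M1}
\newtheorem*{mtwo}{Theorem M2}
\newtheorem*{mthree}{Theorem M3}
\newtheorem*{mfour}{Theorem M4}
\def\Lb{\underline L}\def\lb{\underline\ell}\def\chib{\underline\chi}
\def\etab{\underline\eta}\def\omb{\underline\omega}\def\Gab{\underline\Gamma}
\def\nz{\mathring\nabla}\def\gz{\mathring\gamma}\def\les{\lesssim}
\def\ep{\epsilon}\def\Om{\Omega}\def\si{\sigma}\def\pr{\partial}
\def\DD{\mathcal D}\def\KK{\mathcal K}\def\NN{\mathcal N}\def\EE{\mathcal E}
\def\RR{\mathcal R}\def\OO{\mathcal O}\def\UU{\mathcal U}\def\MM{\mathcal M}
\title{Stability of Cauchy horizons in all dimensions}
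\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In 2017, Dafermos and Luk proved that the Kerr Cauchy horizon is $C^0$--stable for the vacuum equations in $3+1$ dimensions. We prove, without symmetry assumptions, that non-degenerate Killing Cauchy horizons with compact bifurcation surface are $C^0$--stable for the Einstein--Maxwell equations, in every dimension and for every cosmological constant. This covers the interiors of Reissner--Nordstr\"om, Kerr--Newman and Myers--Perry black holes. The same theorem shows that data with a cylindrical end modelled on an extremal throat develop a Cauchy horizon. The perturbation only has to be summable along the end. If it decays exponentially, the metric is H\"older continuous at the horizon, with exponent given by the decay rate. The proof uses weighted estimates for Bianchi pairs, and needs neither renormalized curvature components nor elliptic estimates.
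\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Einstein--Maxwell equations and Cauchy horizons}
Let $n\geq3$ and $\Lambda\in\mathbb R$. The Einstein--Maxwell equations for an $(n+1)$--dimensional Lorentzian metric $g$ and a $2$--form $F$ are
\begin{equation}\label{EM}
{\rm Ric}_{\mu\nu}-\tfrac12Rg_{\mu\nu}+\Lambda g_{\mu\nu}=2F_{\mu\lambda}F_\nu{}^\lambda-\tfrac12g_{\mu\nu}F_{\lambda\kappa}F^{\lambda\kappa},\qquad dF=0,\qquad D^\mu F_{\mu\nu}=0,
\end{equation}
where $D$ is the Levi-Civita connection. The case $F=0$ is vacuum. An initial data set $\DD=(h,K,\mathbf E,\mathbf B)$ on an $n$--manifold $\Sigma$ consists of a metric, a second fundamental form, an electric $1$--form and a magnetic $2$--form, subject to the constraint equations. Smooth data have a unique maximal globally hyperbolic development $\MM$, and every development of an open subset of the data embeds in $\MM$ \cite{CB,CBG}.

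For charged or rotating stationary black holes, $\MM$ extends smoothly across a null hypersurface, the \emph{Cauchy horizon}. Penrose's strong cosmic censorship conjecture asserts that generic developments are inextendible. In Christodoulou's formulation \cite{Chr}, the extensions to be excluded are those with continuous metric and locally square integrable Christoffel symbols. We study how much of the Cauchy horizon survives a nonlinear perturbation.

\subsection{Previous works on the stability of Cauchy horizons}
In spherical symmetry, and with a scalar field added to \eqref{EM}, Dafermos \cite{Da} proved that the Reissner--Nordstr\"om Cauchy horizon is $C^0$--stable. We refer to Luk and Oh \cite{LO} for its generic $C^2$--instability, to Costa, Gir\~ao, Nat\'ario and Silva \cite{CGNS} for $\Lambda\ne0$, to Kehle and Van de Moortel \cite{KV} for non-integrable decay, and to Gajic and Luk \cite{GL} for extremal interiors.

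Without symmetry, Luk \cite{Luk} constructed local vacuum spacetimes with a weak null singularity. Fluids and Vlasov matter were added in \cite{So,SSW}. The closest result to ours is the following, stated informally.
\begin{thm}[Dafermos--Luk \cite{DL}]\label{thmDL}
Let $n=3$, $F=0$ and $\Lambda=0$. Consider data on a spacelike hypersurface inside a rotating subextremal Kerr black hole, which converge to the Kerr data at a suitable inverse polynomial rate. Then the maximal development extends with continuous metric across a piece of Cauchy horizon.
\end{thm}
Luk and Sbierski \cite{LS} and Gurriaran \cite{Gu} have since shown that this horizon is singular under suitable assumptions on the tails. Both works concern Kerr in vacuum. To our knowledge, the analogue of Theorem \ref{thmDL} was open for Reissner--Nordstr\"om, for Kerr--Newman, and in dimensions $n\geq4$.

A related question concerns data with a cylindrical end, such as the slices $\{t=0\}$ of extremal black holes. Non-stationary data of this kind were constructed by Dain and Gabach Cl\'ement \cite{DG}, who asked what becomes of the end under evolution; see also \cite{CM}. Linear waves were studied in \cite{DD}. For an asymptotically flat end, the domain of dependence of the far region is described by the exterior stability theorems \cite{KN,Sh}. We are not aware of a nonlinear counterpart for cylindrical ends.

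\subsection{Stationary interiors and extremal throats}
Throughout, $S$ is a closed $(n-1)$--manifold with points $y$.
\begin{df}\label{definterior}
A \emph{stationary interior} is a solution $(g_0,F_0)$ of \eqref{EM} on $(r_-,r_+)\times\mathbb R_\si\times S$ such that:
\begin{enumerate}
\item $\xi=\pr_\si$ preserves $g_0$ and $F_0$, and $-r$ is a time function with spacelike level sets;
\item in a smooth extension, $\xi$ vanishes on a spacelike copy $S_-$ of $S$ with trivial normal bundle, and acts on this bundle as a boost of unit rate;
\item near $r=r_-$, the solution is the past wedge of a $\xi$--invariant tubular neighborhood of $S_-$.
\end{enumerate}
Its \emph{reference data} $\DD_0$ are those induced on $\{r=r_0\}$, for any fixed $r_0\in(r_-,r_+)$.
\end{df}
Examples are the regions between the inner and the event horizon of the Kerr--Newman(--(anti-)de Sitter), Reissner--Nordstr\"om--Tangherlini and Myers--Perry solutions, whenever the inner horizon is regular and non-degenerate. There $\si=\kappa_-t$ in coordinates co-rotating with the inner horizon, and $\kappa_->0$ is its surface gravity.

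\begin{df}\label{defthroat}
An \emph{extremal throat} is a solution of \eqref{EM} of the form
\[
g_0=\Theta\Big(-r^2dt^2+\frac{dr^2}{r^2}\Big)+\gamma_0(Dy,Dy),\qquad F_0=\psi\,dr\wedge dt+\tfrac12B_{AB}Dy^A\wedge Dy^B,
\]
where $Dy=dy+k\,r\,dt$, and $k$ is a vector field on $S$ which preserves the functions $\Theta>0$ and $\psi$, the metric $\gamma_0$ and the $2$--form $B$ on $S$. Its \emph{reference data} $\DD_0$ are those induced on $\{t=0\}$, with $\si:=-\log r$.
\end{df}
The near-horizon geometries of extremal Kerr--Newman and Myers--Perry black holes have this form \cite{KL}.

\subsection{Rough version of the main theorem}
Fix an integer $N>\frac n2+1$. Sobolev norms on $\mathbb R\times S$ refer to a product metric.
\begin{thm}[Main Theorem (first version)]\label{rough}
Let $\DD_0$ be the reference data of a stationary interior or of an extremal throat. Let $(\Sigma,\DD)$ be smooth data for \eqref{EM}, where $\Sigma$ contains $[0,\infty)_\si\times S$ as a closed subset. Set
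\[
c_j:=\|\DD-\DD_0\|_{H^{N+4}([j,j+1]\times S)}.
\]
\begin{enumerate}
\item If $\sum_jc_j<\infty$, then $\MM$ extends with continuous metric across a null hypersurface $\mathcal{CH}\simeq(-\infty,u_0)\times S$ which emanates from the end. The induced metrics on its sections converge to the unperturbed one as $u\to-\infty$.
\item If $c_j\les e^{-aj}$ with $0<a<1$, then the extended metric is locally in $C^{0,a}\cap W^{1,p}$ for all $p<\frac1{1-a}$. In particular, its Christoffel symbols are locally square integrable if $a>\frac12$.
\end{enumerate}
\end{thm}
No smallness or symmetry is assumed. For interiors, part 1 allows the rate $t^{-1-\delta}$, and even $t^{-1}(\log t)^{-1-\delta}$. In part 2, the rate $e^{-\alpha t}$ allows any $a<1$ with $a\leq\alpha/\kappa_-$, in agreement with the linear theory \cite{HV}. For throats, part 2 applies to data which converge like $r^a$.

\begin{rk}
Here are two situations in which the decay hypothesis is known.
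\begin{itemize}
\item The charged Brill--Lindquist data \cite{BL} on $\mathbb R^3\setminus\{x_i\}$ are
\[
h=(\phi_+\phi_-)^2dx^2,\quad K=0,\quad\mathbf E=d\log(\phi_+/\phi_-),\quad\mathbf B=0,\quad \phi_\pm=1+\textstyle\sum_i\alpha_i^\pm|x-x_i|^{-1},
\]
with $\alpha_i^\pm\geq0$. Suppose that $\alpha_1^+>0=\alpha_1^-$. With $r=|x-x_1|$, they differ by $O(r)$ from the data of $AdS_2\times\mathbb S^2$ with radius $\alpha_1^+\phi_-(x_1)$. So part 2 applies for every $a<1$, whatever the other black holes are.
\item By \cite[Theorem 1.1]{Hi}, small smooth perturbations of a non-degenerate Reissner--Nordstr\"om--de Sitter solution converge exponentially to a nearby Kerr--Newman--de Sitter solution, in a region which reaches slightly inside the event horizon. If the charge is non-zero, part 2 applies for some $a>0$.
\end{itemize}
For asymptotically flat Kerr--Newman black holes, exterior stability is still being developed \cite{FGW}. There the decay is a hypothesis on interior data, as in Theorem \ref{thmDL}.
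\end{rk}
\begin{rk}
We do not claim that $\mathcal{CH}$ is singular, or that the extension solves \eqref{EM} beyond it. We also assume more derivatives along the data than \cite{DL}, where finer estimates are obtained.
\end{rk}

The proof uses a double null foliation, as does \cite{DL}. Its main features are the following.
\begin{enumerate}
\item Each component is multiplied by the power of the null lapse dictated by its order. The equations then form a closed quadratic system, in which most components are damped. The bookkeeping uses signatures \cite{CK}, in the two-index form of An \cite{An}. First order frame formulations go back to \cite{Fr}; see also \cite{RT}, and \cite{RS} for the double null equations in higher dimensions.
\item The curvature is controlled by weighted identities for Bianchi pairs, in the spirit of the $r^p$--method \cite{DR,Ho,Sh}. As in Shen \cite{Sh}, the Ricci coefficients and the curvature are estimated with the same number of derivatives. This lets us dispense with the renormalized curvature and the elliptic estimates of \cite{Luk,DL}.
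\item The four weights \eqref{weights} are compatible with all products allowed by the signature. We localize the energies around null lines, and this is what permits merely summable data.
\end{enumerate}

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{secprel} derives the equations and introduces a common class of backgrounds.
\item Section \ref{secmain} states the precise theorem and deduces it from Theorems M0--M4.
\item Sections \ref{seccurv} and \ref{secricci} estimate the curvature and the Ricci coefficients.
\item Section \ref{secext} treats the data, the continuation argument and the horizon.
\item Appendix \ref{secapp} deduces Theorem \ref{rough}.
\end{itemize}

\section{Preliminaries}\label{secprel}
\subsection{Geometric set-up}
We use coordinates $(\tau,\si,y)$, with $\tau$ increasing to the future, and set $u:=\tau-\si$, $v:=\tau+\si$. A metric is in \emph{double null gauge} if
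\begin{equation}\label{metric}
g=-\Om^2du\,dv+\gamma\big(dy-\tfrac12b\,du,\;dy-\tfrac12b\,du\big),
\end{equation}
where $\Om>0$, and $\gamma$ and $b$ are a metric and a vector field on $S$ depending on $(\tau,\si)$. Set
\[
L:=\pr_\tau+\pr_\si,\qquad\Lb:=\pr_\tau-\pr_\si+b,\qquad e_4:=\Om^{-1}L,\qquad e_3:=\Om^{-1}\Lb.
\]
Then $g(e_3,e_4)=-2$. The fields $-\Om^{-2}L$ and $-\Om^{-2}\Lb$ are the gradients of $u$ and $v$, so they are geodesic.

Fix a metric $\gz$ on $S$, with connection $\nz$. A \emph{frame} is a bundle isometry $e:(TS,\gz)\to(TS,\gamma)$. We write $e_A$ for the image of a local $\gz$--orthonormal basis, and we impose
\[
g(D_Le_A,e_B)=0,\qquad\text{and set}\qquad E_A:=\Om e_A.
\]
Capital indices are thus indices of the fixed bundle $(TS,\gz)$. The operators $L,\Lb,E_A$ act on such tensors through $\nz$, and the horizontal connection coefficients $\Gamma,\Gab$ below are differences from $\nz$. To check an identity at a point, one may use a basis which is $\nz$--parallel at that point.

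The Ricci coefficients are defined by
\begin{equation}\label{ricci}
\begin{aligned}
D_Le_4&=(\omega-1)e_4,&D_{\Lb}e_3&=(\omb-1)e_3,\\
D_Le_3&=-(\omega-1)e_3+2\etab_Ae_A,&D_{\Lb}e_4&=-(\omb-1)e_4+2\eta_Ae_A,\\
D_Le_A&=\etab_Ae_4,&D_{\Lb}e_A&=\eta_Ae_3+\Gab_{AB}e_B,\\
D_{E_A}e_4&=\chi_{AB}e_B-\zeta_Ae_4,&D_{E_A}e_3&=\chib_{AB}e_B+\zeta_Ae_3,\\
D_{E_A}e_B&=\Gamma_{ABC}e_C+\tfrac12\chi_{AB}e_3+\tfrac12\chib_{AB}e_4.
\end{aligned}
\end{equation}
Note that they contain a factor $\Om$ compared with the usual ones. Since $\Om^{-2}L$ and $\Om^{-2}\Lb$ are geodesic, and $[L,E_A]$, $[\Lb,E_A]$ are tangent to $S$, we have
\begin{equation}\label{logOm}
\omega=1+L\log\Om,\qquad\omb=1+\Lb\log\Om,\qquad E_A\log\Om=\tfrac12(\eta+\etab)_A,\qquad\zeta=\tfrac12(\eta-\etab).
\end{equation}
With $R(X,Y)=[D_X,D_Y]-D_{[X,Y]}$ and indices $a,b,c,d\in\{3,4,A\}$, we define
\[
\hat F_{ab}:=\Om F(e_a,e_b),\qquad\hat G_{abc}:=\Om^2(D_{e_c}F)(e_a,e_b),\qquad\hat R_{abcd}:=\Om^2g(R(e_a,e_b)e_c,e_d).
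\]

\subsection{Signature and schematic notation}
A component of $\hat F$ has order $m=1$, and a component of $\hat G$ or $\hat R$ has order $m=2$. Let $s$ be the number of its indices $4$ minus the number of its indices $3$. Its \emph{signature} is $(\ell,\lb):=(m+s,m-s)$.

\begin{df}
The \emph{unknowns} are the \emph{curvature components} $\hat R,\hat G$, and the following \emph{connection components}, which have order $1$ and the indicated signatures:
\[
(2,0):\ \chi,\omega,\hat F_{4A};\qquad(1,1):\ \eta,\etab,\Gamma,E,\hat F_{34},\hat F_{AB};\qquad(0,2):\ \chib,\omb,\Gab,b,\hat F_{3A}.
\]
The \emph{type} of a signature $(\ell,\lb)$ is $3$ if $\lb=0$, and $\min(\ell,2)$ otherwise.
\end{df}
We give $L$, $\Lb$ and $\nz$ the signatures $(2,0)$, $(0,2)$ and $(0,0)$, and we add signatures in products. The letter $Q$ denotes a constant linear combination of contractions of products of two unknowns, each product having the signature of the equation in which it appears.

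Let $T$ be one of the tensors $F$, $DF$, $R$, and let $\hat T_I$ be a normalized component of order $m$ and signature $(\ell,\lb)$. By \eqref{ricci} and \eqref{logOm},
\begin{equation}\label{covariant}
\begin{gathered}
\Om^{m+1}(D_4T)_I=(L+\ell)\hat T_I+Q,\qquad\Om^{m+1}(D_3T)_I=(\Lb+\lb)\hat T_I+Q,\\
\Om^{m+1}(D_AT)_I=E_A\hat T_I+Q.
\end{gathered}
\end{equation}
For instance, in the first identity the factor $\Om^m$ contributes $-m(\omega-1)\hat T_I$, and the null indices contribute $-s(\omega-1)\hat T_I$. Every other term replaces an index $3$ by $A$, or $A$ by $4$, and carries a factor $\etab$. It therefore has signature $(\ell+2,\lb)$.

\subsection{Null structure equations}
\begin{prop}\label{structure}
In double null gauge we have
\begin{align*}
(L+1)E_A&=\omega E_A-\chi_{AB}E_B,\\
Lb&=2(\etab_A-\eta_A)E_A,\\
(L+2)\chi_{CA}&=\hat R_{4C4A}+2\omega\chi_{CA}-\chi_{CB}\chi_{BA},\\
(L+1)\eta_A&=\tfrac12\hat R_{434A}+\omega\eta_A+(\etab_B-\eta_B)\chi_{BA},\\
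(L+1)\Gamma_{CAB}&=\hat R_{4CAB}+\omega\Gamma_{CAB}-\chi_{CD}\Gamma_{DAB}+\etab_A\chi_{CB}-\etab_B\chi_{CA},\\
L\Gab_{AB}&=\hat R_{43AB}+2(\etab_C-\eta_C)\Gamma_{CAB}+2\etab_A\eta_B-2\etab_B\eta_A,\\
(\Lb+2)\chib_{CA}&=\hat R_{3C3A}+2\omb\,\chib_{CA}-\chib_{CB}\chib_{BA}+\Gab_{CB}\chib_{BA}+\Gab_{AB}\chib_{CB},\\
(\Lb+1)\etab_A&=\tfrac12\hat R_{343A}+\omb\,\etab_A+(\eta_B-\etab_B)\chib_{BA}+\Gab_{AB}\etab_B,\\
L\omb+\Lb\omega&=\tfrac12\hat R_{4343}-|\eta-\etab|^2+2\eta\cdot\etab,\\
L\omb-\Lb\omega&=|\etab|^2-|\eta|^2,\\
(L+\ell)\hat F_{ab}&=\hat G_{ab4}+Q.
\end{align*}
\end{prop}
\begin{proof}
The first two equations compute $[L,E_A]$ and $[L,\Lb]=Lb$ from \eqref{ricci}. In the same way, $[\Lb,E_C]=(\omb-1)E_C+(\Gab_{CB}-\chib_{CB})E_B$. Put $A_X:=g(D_Xe_c,e_d)$. Then
\[
g(R(X,Y)e_c,e_d)=XA_Y-YA_X-A_{[X,Y]}+g(D_Xe_c,D_Ye_d)-g(D_Ye_c,D_Xe_d).
\]
Take $X=L$, $Y\in\{E_C,\Lb\}$ and $cd\in\{4A,AB\}$. Then $A_X=0$, and we obtain the equations for $\chi,\eta,\Gamma,\Gab$. The curvature of $\nz$ does not enter, because $L$ has no component along $S$. Take $X=\Lb$, $Y\in\{E_C,L\}$ and $cd=3A$. Again $A_X=0$, and we obtain the equations for $\chib,\etab$. The choice $X=L$, $Y=\Lb$, $cd=43$ gives $L\omb+\Lb\omega$, while $L\omb-\Lb\omega=[L,\Lb]\log\Om$. The last equation is \eqref{covariant}.
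\end{proof}
Thus each connection component $X$ satisfies an equation of the form
\begin{equation}\label{transport}
(L+\ell)X=\Psi+Q\qquad\text{or}\qquad(\Lb+\lb)X=\Psi+Q,
\end{equation}
where $\Psi$ is zero or a multiple of a curvature component with the signature of the equation. The second form applies to $\chib,\etab,\omega$, and the first to all the others.

\subsection{Bianchi equations}
\begin{df}
A \emph{Bianchi pair} consists of two arrays $\psi_1,\psi_2$ of curvature components, of signatures $(\ell_1,\lb_1)$ and $(\ell_2,\lb_2)=(\ell_1-1,\lb_1+1)$, such that
\begin{equation}\label{pair}
(\Lb+\lb_1)\psi_1=M^AE_A\psi_2+Q,\qquad(L+\ell_2)\psi_2=(M^A)^TE_A\psi_1+Q,
\end{equation}
where the matrices $M^A$ are $\nz$--parallel. We call it a pair of class $\ell_2\in\{0,1,2,3\}$.
\end{df}
\begin{prop}\label{bianchi}
Let $(g,F)$ solve \eqref{EM}. Each curvature component of type $t$ is a linear combination of members of Bianchi pairs of class $t$.
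\end{prop}
\begin{proof}
Let $\Phi_{abJ}$ denote $R_{abcd}$ with $J=cd$, or $D_cF_{ab}$ with $J=c$. By the Bianchi identity and \eqref{EM}, the tensors $D_{[e}\Phi_{ab]J}$ and $D^a\Phi_{abJ}$ are sums of contractions of $F\otimes DF$ and $R\otimes F$. After multiplication by $\Om^3$ these are terms $Q$, since a contraction does not change $s$. Omit $J$ and these terms, and write $\rho=\frac12\Phi_{34}$. The null components of the two equations give
\begin{align*}
D_3\Phi_{4A}&=D_B\Phi_{BA}-D_A\rho,&D_4\rho&=-D_A\Phi_{4A},&D_4\Phi_{AB}&=D_A\Phi_{4B}-D_B\Phi_{4A},\\
D_4\Phi_{3A}&=D_B\Phi_{BA}+D_A\rho,&D_3\rho&=D_A\Phi_{3A},&D_3\Phi_{AB}&=D_A\Phi_{3B}-D_B\Phi_{3A}.
\end{align*}
Give $\Xi:=(\rho,\Phi_{AB})$ the norm $\rho^2+\frac12\sum_{A,B}\Phi_{AB}^2$. Then each line is symmetric. By \eqref{covariant}, the normalized arrays $(\Phi_{4A},\Xi)$ and $(\Xi,\Phi_{3A})$ are Bianchi pairs.

Let $j\in\{1,0,-1\}$ be the contribution of $J$ to $s$. These two pairs have classes $2+j$ and $1+j$. The components $\Phi_{4A}$, $\Xi$, $\Phi_{3A}$ have types $3,2,2$ if $j=1$, types $2,2,1$ if $j=0$, and types $2,1,0$ if $j=-1$. So each belongs to a pair whose class is its type, except $\Phi_{4A}$ when $j=-1$. For that one we use
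\[
\hat R_{4A3B}=\hat R_{3B4A},\qquad\hat G_{4A3}=\hat G_{3A4}-\hat G_{34A},
\]
where the right sides have $j\geq0$.
\end{proof}

\subsection{Model solutions}
Set $U:=-e^{-u}$, $V:=-e^{-v}$ and $z:=UV=e^{-2\tau}$.
\begin{df}\label{model}
A \emph{model} is a solution $(g_0,F_0)$ of \eqref{EM} on $\{U\leq0,\,V\leq0,\,z\leq1\}\times S$, smooth up to the boundary and invariant under the boosts $(U,V,y)\mapsto(\lambda U,\lambda^{-1}V,y)$, such that
\[
g_0=-\varpi_0^2\,dU\,dV+\gamma_0\big(dy+\tfrac12\beta V dU,\;dy+\tfrac12\beta VdU\big).
\]
Here $\varpi_0>0$, $\gamma_0$ and $\beta$ are smooth in $(z,y)\in[0,1]\times S$.
\end{df}
On $\{\tau\geq0\}$, a model has the form \eqref{metric}, with $\Om_0=e^{-\tau}\varpi_0$ and $b_0=z\beta$. Its Cauchy horizon is $\{UV=0\}$. We take $\gz:=\gamma_0|_{\tau=0}$, and $e={\rm Id}$ on $\{\tau=0\}$. The unknowns $X_0$ of the model are independent of $\si$.

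\begin{lem}\label{background}
Let $d_X:=e^{-\tau}$ if $X$ has type $1$, and $d_X:=e^{-2\tau}$ otherwise. Then $|\nz^jX_0|\les_jd_X$ for all $j$.
\end{lem}
\begin{proof}
The frame solves $\pr_ze=-\frac12\gamma_0^{-1}(\pr_z\gamma_0)e$, so it is smooth in $z\in[0,1]$. This gives the claim for $E$. It is immediate for $b_0=z\beta$, $\omega_0=L\log\varpi_0$ and $\omb_0=\Lb\log\varpi_0$.

The vectors $\bar e_4:=e^\si e_4=2\varpi_0^{-1}\pr_V$ and $\bar e_3:=e^{-\si}e_3=2\varpi_0^{-1}(\pr_U-\frac12V\beta)$ are smooth up to $U=V=0$. Each remaining unknown has the form $X_0=\Om_0^me^{-s\si}\bar X$, where $\bar X$ is the corresponding unnormalized quantity in the smooth frame $(\bar e_3,\bar e_4,e_A)$. Evaluating at $\si=0$, where $U=V=-e^{-\tau}$, gives $X_0=O(e^{-m\tau})$. If $s\ne0$, then $\bar X$ is homogeneous of non-zero degree under boosts. It therefore vanishes at $U=V=0$, and we gain another factor $e^{-\tau}$. The same applies to angular derivatives.
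\end{proof}

\section{Main theorem}\label{secmain}
\subsection{Fundamental norms}
Fix a model and $a\in(0,1)$, and set $\theta:=\frac{1-a}4$. An \emph{envelope} is an integrable $C^1$ function $f:[0,\infty)\to(0,\infty)$ such that
\begin{equation}\label{envelope}
-af\leq f'\leq\tfrac\theta2f.
\end{equation}
It tends to $0$ at infinity. For $\si_0\geq1$, we set
\[
\ep:=\sup_{[\si_0,\infty)}f+\int_{\si_0}^\infty f,\qquad\mu:=f/\ep.
\]
Then $\ep\to0$ as $\si_0\to\infty$. On $[\si_0,\infty)$ we have $\mu\leq1$ and $\int\mu\leq1$. Unless stated otherwise, implicit constants depend only on the model, $a$ and $N$.

The \emph{weights} are
\begin{equation}\label{weights}
w_0:=\mu(-u),\qquad w_3:=\mu(v),\qquad w_2:=\mu(v)\big(e^{-2\theta\tau}+\mu(-u)\big),\qquad w_1:=\sqrt{w_0w_2}.
\end{equation}
For an unknown $X$ of type $t$, we write $w_X:=w_t$ and $\check X:=X-X_0$.

Fix $\bar T>0$ and $v_*\geq\si_0+2\bar T+2$. For $T\leq\bar T+\frac12$, the \emph{bootstrap region} is $\KK_T\times S$, where
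\[
\KK_T:=\{0\leq\tau\leq T,\ u\leq-\si_0,\ v\leq v_*\}.
\]
Its slices $I_\tau=[\si_0+\tau,v_*-\tau]$ have length at least $1$. With $\pr:=(\pr_\si,\nz)$, we set
\[
\|\psi\|(\tau,\si):=\sum_{j\leq N}\|\pr^j\psi(\tau,\cdot)\|_{L^2((I_\tau\cap[\si-1,\si+1])\times S)}.
\]
Since $N>\frac n2+1$, this norm controls the $C^1$ norm and is an algebra norm, with uniform constants. We define
\[
\RR(T):=\max_{X\text{ curvature}}\sup_{\KK_T}\frac{\|\check X\|}{w_X},\qquad\OO(T):=\max_{X\text{ connection}}\sup_{\KK_T}\frac{\|\check X\|}{w_X},\qquad\NN:=\RR+\OO,
\]
and
\[
\EE(T)^2:=\ep^2+\NN(T)^4+\int_0^Te^{-\theta\tau}\NN(\tau)^2d\tau.
\]

\subsection{Main theorem}
\begin{thm}[Main Theorem]\label{main}
Let $\DD_0$ be the data of a model on $\{\tau=0\}$, and let $f$ be an envelope. Let $(\Sigma,\DD)$ be smooth data for \eqref{EM}, with $[0,\infty)\times S$ a closed subset of $\Sigma$. Assume that
\begin{equation}\label{hyp}
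\|\DD-\DD_0\|_{H^{N+2}([\si,\si+1]\times S)}\leq f(\si)\qquad\text{for all }\si\geq0.
\end{equation}
Then the following holds for $\si_0$ large enough.
\begin{enumerate}
\item The maximal development $\MM$ contains the region $\UU:=\{\tau>0,\ u<-\si_0\}\times S$ in double null gauge, and there $\|\check X\|\les\ep w_X$ for every unknown $X$.
\item Let $\varpi:=e^\tau\Om$. The quantities $q\in\{\log\varpi,\gamma,b\}$ extend continuously to $\mathcal{CH}:=\{V=0\}$ in the coordinates $(u,V,y)$, and
\begin{equation}\label{close}
|q-q_0|\les f(-u)+\int_{-u}^\infty f.
\end{equation}
The spacetime $\MM$ extends with continuous Lorentzian metric across $\mathcal{CH}$.
\item If $f(\si)=Ce^{-a\si}$, the extended metric is locally in $C^{0,a}\cap W^{1,p}$ for all $p<\frac1{1-a}$.
\end{enumerate}
\end{thm}

\subsection{Main intermediate results}
In the following statements, we assume \eqref{hyp} and that $\ep$ is small. A \emph{solution on $\KK_T$} is a smooth solution of \eqref{EM} in double null gauge on $\KK_T\times S$, which attains the data $\DD$ and has $e=(\gz^{-1}\gamma)^{-1/2}$ on $\{\tau=0\}$.
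\begin{mzero}
There is a solution on $\KK_T$ for some $T>0$, and $\NN(0)\les\ep$.
\end{mzero}
\begin{mone}
Every solution on $\KK_T$ satisfies $\RR(T)\les\EE(T)$.
\end{mone}
\begin{mtwo}
Every solution on $\KK_T$ satisfies $\OO(T)\les\EE(T)$.
\end{mtwo}
\begin{mthree}
Solutions are unique. Let $T_*\leq\bar T$. If there is a solution on $\KK_T$ for all $T<T_*$, and $\sup_{T<T_*}\NN(T)<\infty$, then there is a solution on $\KK_T$ for some $T>T_*$.
\end{mthree}
\begin{mfour}
Part 1 of Theorem \ref{main} implies parts 2 and 3.
\end{mfour}

\subsection{Proof of the main theorem}
Let $T_*$ be the supremum of the $T\leq\bar T$ for which there is a solution on $\KK_T$ with $\NN(T)\leq\ep^{2/3}$. Theorem M0 gives $T_*>0$. For $T<T_*$, Theorems M1 and M2 give
\[
\NN(T)^2\les\ep^2+\int_0^Te^{-\theta\tau}\NN(\tau)^2d\tau.
\]
Gr\"onwall's lemma yields $\NN(T)\les\ep$, with a constant independent of $\bar T$ and $v_*$. For small $\ep$, Theorem M3 and the continuity of $\NN$ force $T_*=\bar T$. Letting $\bar T,v_*\to\infty$ and using uniqueness, we obtain a solution on $\{\tau\geq0,\ u\leq-\si_0\}\times S$ with the stated bounds.

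Along a past directed causal curve, $u$ and $v$ do not increase, and $\tau$ is a time function. Such a curve stays in a compact set and, if inextendible, reaches $\{\tau=0\}$. Hence $\UU$, with its past boundary, is a future development of $\{\si>\si_0\}\subset\Sigma$. It therefore embeds in $\MM$. This proves part 1, and Theorem M4 gives the rest.\qed

\section{Curvature estimates (Theorem M1)}\label{seccurv}
\subsection{Properties of the weights}
\begin{lem}
On $\KK_T$, the functions $\log w_t$ are uniformly Lipschitz, and
\begin{gather}
w_2\les w_1\les w_0\leq1,\qquad w_2\les w_3\leq1,\qquad w_1^2+w_0w_3\les w_2,\label{w1}\\
e^{-2\tau}w_0+e^{-\tau}w_1+e^{-\tau}w_3\les e^{-\theta\tau}w_2,\qquad e^{-\tau}w_0\les e^{-\theta\tau}w_1,\label{w2}\\
\frac{w_2}{w_3}=e^{-2\theta\tau}+\mu(-u),\qquad\frac{w_2}{w_0}=\frac{w_1^2}{w_0^2}\leq e^{-\theta\tau}+\mu(v).\label{w3}
\end{gather}
Moreover, $L\log w_0=\Lb\log w_3=0$, and
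\begin{equation}\label{w4}
L\log w_1\geq-(a+\theta),\qquad L\log w_2,\ L\log w_3\geq-2(a+\theta),\qquad\Lb\log w_t\geq-2\theta.
\end{equation}
\end{lem}
\begin{proof}
We have $v=-u+2\tau\geq-u\geq\si_0$. Hence \eqref{envelope} gives
\[
e^{-2a\tau}\mu(-u)\leq\mu(v)\leq e^{\theta\tau}\mu(-u).
\]
The upper bound proves \eqref{w3}, and \eqref{w1} follows. Next, $w_3\leq e^{2\theta\tau}w_2$. Since $1-a=4\theta$ and $\theta<\frac14$, we obtain
\[
e^{-\tau}w_3\leq e^{-2\theta\tau}w_2,\qquad e^{-2\tau}w_0\leq e^{-8\theta\tau}w_3\leq e^{-6\theta\tau}w_2.
\]
Multiplying the last inequality by $w_2$ or by $w_0$ and taking square roots gives the rest of \eqref{w2}. The statements on derivatives follow from \eqref{envelope} and $Lu=\Lb v=0$, $Lv=\Lb u=2$.
\end{proof}

\begin{lem}\label{product}
Let $X,Y$ be unknowns, and let $t$ be the type of the sum of their signatures. Then
\[
w_Xw_Y\les w_t,\qquad d_Xw_Y\les e^{-\theta\tau}w_t.
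\]
\end{lem}
\begin{proof}
If $t=0$ or $t=3$, both factors have type $t$, and the claim is clear. If $t=1$, the factors have types $0$ and $1$. We then use $w_0\leq1$ and the last inequality of \eqref{w2}.

If $t=2$, then either one factor has type $2$, or the types are $\{1,1\}$, $\{0,3\}$ or $\{1,3\}$. In each case \eqref{w1} gives $w_Xw_Y\les w_2$. If $X$ does not have type $1$, then $d_Xw_Y\les e^{-2\tau}(w_0+w_3)$. If $X$ has type $1$, then $Y$ does not have type $0$, so $d_Xw_Y\les e^{-\tau}(w_1+w_3)$. Both bounds are covered by \eqref{w2}.
\end{proof}

\subsection{Estimates for general Bianchi pairs}
Let $(\psi_1,\psi_2)$ be a Bianchi pair. We also allow a single connection component, regarded as $\psi_1$ if its equation \eqref{transport} is along $\Lb$, and as $\psi_2$ otherwise. The other member is then zero. Let $W_i$ be the weight whose type is that of the signature of the \emph{equation} for $\psi_i$.

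Choose one of the weights $w$, a sign $c=\pm1$, and a point of $\KK_T$. The line of slope $c$ through this point, $\tau\mapsto(\tau,\si_c(\tau))$ with $\si_c'=c$, stays in $\KK_T$ at earlier times. Define
\[
x_i(\tau)^2:=\sum_{j\leq N}\int_{I_\tau\times S}\varrho\,|\pr^j\check\psi_i|^2,\qquad\varrho:=\frac{w^{-2}}{\cosh\big(\theta(\si-\si_c(\tau))\big)},\qquad x^2:=x_1^2+x_2^2.
\]
At the chosen point we have $\|\check\psi_i\|\les w\,x$. On $\{\tau=0\}$ all four weights are comparable to $\mu(\si)$, so Theorem M0 gives $x(0)\les\ep$. It will therefore be enough to prove $x\les\EE(T)$.

For a function $\kappa\geq0$ on $\KK_T$, extended by zero, we write
\[
[\kappa](\tau):=\sum_{k\in\mathbb Z}e^{-\theta|k|/2}\kappa(\tau,\si_c(\tau)+k).
\]
Then $[\kappa]\les\sup\kappa$ and $[\kappa]^2\les[\kappa^2]$. By \eqref{w3} and $\int\mu\leq1$,
\begin{equation}\label{integrable}
\int[w_2/w_3]\,d\tau\les1\quad\text{if }c=-1,\qquad\qquad\int[w_2/w_0]\,d\tau\les1\quad\text{if }c=1.
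\end{equation}

\begin{prop}\label{energy}
Set $Z(\tau):=\NN(\tau)^2+e^{-\theta\tau}\NN(\tau)$ and
\[
\lambda_1:=\lb_1+\inf\Lb\log w-\tfrac{1+c}2\theta,\qquad\lambda_2:=\ell_2+\inf L\log w-\tfrac{1-c}2\theta.
\]
For a Bianchi pair, we have
\begin{equation}\label{ode}
\frac12\frac d{d\tau}x^2+\lambda_1x_1^2+\lambda_2x_2^2\les Z\,\big(x_1[W_1/w]+x_2[W_2/w]\big).
\end{equation}
For a connection component, the same holds with $Z+\RR(T)$ in place of $Z$.
\end{prop}
\begin{proof}
{\bf Step 1.} \emph{Commuted equations.} Subtract the equations of the model from \eqref{pair}, and apply $\pr^j$ with $j\leq N$. The tensors $\phi_i:=\pr^j\check\psi_i$ satisfy
\[
(\Lb+\lb_1)\phi_1=M^AE_A\phi_2+H_1,\qquad(L+\ell_2)\phi_2=(M^A)^TE_A\phi_1+H_2.
\]
The sources contain two kinds of terms. A product $XY$ in $Q$ contributes $\pr^j(\check X\check Y+X_0\check Y+\check XY_0)$. A principal term $X\cdot\nz Y$, with $X\in\{b,E\}$, contributes $\pr^j(\check X\cdot\nz Y_0)$ and $[\pr^j,X\cdot\nz]\check Y$. In both cases, the signatures of $X$ and $Y$ add up to that of the equation.

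Consider the $L^2$ norm of such a term on a box $(I_\tau\cap[\si-1,\si+1])\times S$. By Lemma \ref{background} and the product and commutator estimates in $H^N$ \cite{Ta}, it is bounded by a constant times
\begin{equation}\label{source}
\|\check X\|\|\check Y\|+d_X\|\check Y\|+d_Y\|\check X\|\les Z\,W_i.
\end{equation}
The last inequality is Lemma \ref{product}. For a connection component, \eqref{transport} also contributes $\pr^j\check\Psi$, which is bounded by $\RR(T)W_i$.

{\bf Step 2.} \emph{The weighted identity.} Pair the equations with $\phi_1$ and $\phi_2$, and integrate over $(S,\gz)$. The angular terms are $\frac12b\cdot\nz|\phi_1|^2$ and $E_A\langle\phi_1,M^A\phi_2\rangle$. After integration by parts, they amount to adding $({\rm div}\,b)\phi_1$ and $({\rm div}E_A)M^A\phi_2$ to $H_1$, up to constant factors. These terms also satisfy \eqref{source}. With $H_1$ so modified,
\[
\frac12\int_S\Big((\pr_\tau-\pr_\si)|\phi_1|^2+(\pr_\tau+\pr_\si)|\phi_2|^2\Big)+\int_S\big(\lb_1|\phi_1|^2+\ell_2|\phi_2|^2\big)=\int_S\big(\langle\phi_1,H_1\rangle+\langle\phi_2,H_2\rangle\big).
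\]
Multiply by $\varrho$ and integrate over $I_\tau$. The endpoints of $I_\tau$ move inward with unit speed. They produce, on the left side, the non-negative terms $\int_S\varrho|\phi_1|^2$ at $u=-\si_0$ and $\int_S\varrho|\phi_2|^2$ at $v=v_*$, which we drop. Moreover,
\[
-\tfrac12\Lb\log\varrho\geq\Lb\log w-\tfrac{1+c}2\theta,\qquad-\tfrac12L\log\varrho\geq L\log w-\tfrac{1-c}2\theta.
\]
Summing over $j$ gives the left side of \eqref{ode}. For the right side, cover $I_\tau$ by the boxes centered at those points $\si_c(\tau)+k$ which lie in $I_\tau$. On such a box, $\varrho^{1/2}\les e^{-\theta|k|/2}w^{-1}$. It remains to apply \eqref{source} and the Cauchy--Schwarz inequality.
\end{proof}

Since $1-a-\theta=3\theta$ and $1-2\theta\geq2\theta$, we obtain from \eqref{w4}, for either sign $c$,
\begin{equation}\label{damped}
\begin{aligned}
\lambda_1&\geq\theta&&\text{if }\lb_1\geq1,\\
\lambda_2&\geq\theta&&\text{if }\ell_2\geq1\text{ and }w=w_1,\text{ or if }\ell_2\geq2.
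\end{aligned}
\end{equation}
There are also two undamped cases:
\begin{equation}\label{undamped}
\lambda_1=0\ \text{ if }\ \lb_1=0,\ w=w_3,\ c=-1;\qquad\lambda_2=0\ \text{ if }\ \ell_2=0,\ w=w_0,\ c=1.
\end{equation}
Finally, let $0\leq\kappa(\tau)\les1$ satisfy $\int\kappa\,d\tau\les1$. Then the Cauchy--Schwarz inequality and the monotonicity of $\NN$ give
\begin{equation}\label{Zint}
\int_0^TZ\kappa\,d\tau\les\EE(T),\qquad\int_0^TZ^2\kappa\,d\tau\les\EE(T)^2.
\end{equation}

\subsection{End of the proof of Theorem M1}
For a pair of class $t$ we take $w=w_t$. By Proposition \ref{bianchi}, it suffices to prove $x\les\EE(T)$ in each of the following cases.
\[
\begin{array}{c|c|c|c}
\text{class}&\text{signatures of }\psi_1,\psi_2&\text{signatures of the equations}&W_1,W_2\\\hline
3&(4,0),\ (3,1)&(4,2),\ (5,1)&w_2,\ w_2\\
2&(3,1),\ (2,2)&(3,3),\ (4,2)&w_2,\ w_2\\
1&(2,2),\ (1,3)&(2,4),\ (3,3)&w_2,\ w_2\\
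0&(1,3),\ (0,4)&(1,5),\ (2,4)&w_1,\ w_2
\end{array}
\]

\emph{Classes $1$ and $2$.} Here $\lambda_1,\lambda_2\geq\theta$ by \eqref{damped}, and $W_i\les w$. Thus $x'+\theta x\les Z$, and
\[
x(\tau)\les\ep+\int_0^\tau e^{-\theta(\tau-\tau')}Z(\tau')d\tau'\les\EE(T)
\]
by \eqref{Zint}.

\emph{Class $3$.} Take $c=-1$. Then $\lambda_1=0$ and $\lambda_2\geq\theta$, so $x'\les Z[w_2/w_3]$. We conclude by \eqref{integrable} and \eqref{Zint}.

\emph{Class $0$.} Take $c=1$. Then $\lambda_1\geq\theta$ and $\lambda_2=0$. By \eqref{w3}, we have $[w_1/w_0]^2\les[w_2/w_0]$. Young's inequality absorbs $x_1$ into the damping term of \eqref{ode}, and leaves
\[
\frac d{d\tau}x^2\les(Z^2+xZ)\,[w_2/w_0].
\]
By \eqref{integrable} and \eqref{Zint}, $\sup x^2\les\EE(T)^2+\EE(T)\sup x$. Hence $x\les\EE(T)$.\qed

\section{Ricci coefficients estimates (Theorem M2)}\label{secricci}
We apply Proposition \ref{energy} to each connection component $X$, with $w=w_X$. By Theorem M1, the additional term satisfies $\RR(T)\les\EE(T)$. Proposition \ref{structure} gives the following list, where $W$ is the weight of the equation.
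\[
\begin{array}{l|c|c|c|c}
X&\text{direction}&\text{signature of the equation}&w&W\\\hline
\chi,\ \hat F_{4A}&L&(4,0)&w_3&w_3\\
\eta,\ \Gamma,\ E,\ \hat F_{34},\ \hat F_{AB}&L&(3,1)&w_1&w_2\\
\etab&\Lb&(1,3)&w_1&w_1\\
\chib&\Lb&(0,4)&w_0&w_0\\\hline
\omega&\Lb&(2,2)&w_3&w_2\\
\omb,\ \Gab,\ b,\ \hat F_{3A}&L&(2,2)&w_0&w_2
\end{array}
\]
In the first four rows, \eqref{damped} applies and $W\les w$. Hence $x'+\theta x\les Z+\EE(T)$, which gives $x\les\EE(T)$.

In the fifth row we take $c=-1$, and in the sixth $c=1$. By \eqref{undamped},
\[
x'\les\big(Z+\EE(T)\big)[w_2/w].
\]
The last factor is bounded, and integrable by \eqref{integrable}. So \eqref{Zint} again gives $x\les\EE(T)$.\qed

\section{Initialization and extension (Theorems M0, M3 and M4)}\label{secext}
\subsection{The initial hypersurface (Theorem M0)}
\begin{lem}\label{local}
Let smooth data and a smooth frame $e$ be given on $\{\tau=\tau_1\}\times[\si_1,\si_2]\times S$. For some $\delta>0$, there is a smooth solution in double null gauge on
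\[
\{0\leq\tau-\tau_1\leq\delta,\ \ \si_1+(\tau-\tau_1)\leq\si\leq\si_2-(\tau-\tau_1)\}\times S
\]
which attains them. For any such solution, the values of the unknowns on $\{\tau=\tau_1\}$ are given by smooth functions, independent of $\si$, of the $2$--jet of $h$ and the $1$--jets of $K,\mathbf E,\mathbf B,e$.
\end{lem}
\begin{proof}
Extend the data smoothly to a longer cylinder, ignoring the constraints, and solve the reduced equations in a wave gauge \cite{CB,Ta}. By finite speed of propagation, \eqref{EM} holds on the domain of dependence of the original cylinder. Solve the eikonal equation for $u$ and $v$, with initial values $\tau_1\mp\si$, and transport $y$ and $e$ along $L$. This gives \eqref{metric} for a short time. The domain of dependence is bounded by the level sets of $u$ and $v$ through the two boundary components.

On the slice, $h=\Om^2d\si^2+\gamma(dy+\frac12b\,d\si,dy+\frac12b\,d\si)$, which determines $\Om$, $\gamma$ and $b$. The vector $\frac12(e_3+e_4)$ is the unit normal of the slice, and $\frac12(e_4-e_3)$ is the unit normal of its level sets of $\si$. So $h,K,e$ determine the covariant derivatives of the frame along $E_A$ and along $L-\Lb$. By \eqref{ricci}, the former give $\chi,\chib,\Gamma$, and the latter give $\eta,\etab,\Gab$ and $\omega+\omb$. Also $\omega-\omb=(L-\Lb)\log\Om$. The Gauss, Codazzi and Einstein equations determine $\hat R$. The Maxwell equations determine the normal derivative of $F$, and hence $\hat G$.
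\end{proof}
The lemma gives a solution on $\KK_T$ for small $T$. It also applies to the model. Since $H^N$ is an algebra stable under smooth functions, \eqref{hyp} yields $\|\check X\|(0,\si)\les f(\si)=\ep\mu(\si)$. This proves Theorem M0.\qed

\subsection{Continuation argument (Theorem M3)}
The equations \eqref{transport} and \eqref{pair} provide an energy for every unknown. Apply the identity in Step 2 of Proposition \ref{energy}, with $\varrho=1$, to the difference of two solutions. By Lemma \ref{local}, their unknowns agree initially. By Gr\"onwall's lemma, they agree everywhere, and $\Om$ is recovered from \eqref{logOm}. This proves uniqueness.

Now suppose that $\NN$ is bounded on $[0,T_*)$. Then all the unknowns $X$ are bounded in $C^1(I_\tau\times S)$. For $M>N$, commute with $\pr^j$, $j\leq M$, and use the same identity with $\varrho=1$. The Moser inequalities \cite{Ta} bound the sources by $C_M(1+\|X\|_{C^1})\|X\|_{H^M}$, where the norms are summed over all unknowns. Hence every $H^M$ norm stays bounded. The equations then bound all $\tau$--derivatives, so the unknowns extend smoothly to $\tau=T_*$. The linear equations
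\begin{equation}\label{frame}
L\log\varpi=\omega,\qquad Le_A=-\chi_{AB}e_B
\end{equation}
show that $\Om$ stays positive and that $e$ stays invertible. We thus have a solution on $\KK_{T_*}$.

Apply Lemma \ref{local} at $\tau_1=T_*$. The old and the new unknowns agree on this slice. Both satisfy \eqref{transport} and \eqref{pair}, which determine all $\tau$--derivatives. They therefore match smoothly.\qed

\subsection{The Cauchy horizon (Theorem M4)}
{\bf Step 1.} \emph{Estimates for the metric.} By part 1 of Theorem \ref{main}, Lemma \ref{background} and the Sobolev embedding, $|\pr^{\leq1}b|\les1$ and
\[
|\pr^{\leq1}(\omega,\chi)|\les e^{-2\tau}+f(v),\qquad|\pr^{\leq1}Lb|\les(e^{-\tau}+\ep w_1)^2\les e^{-2\tau}+f(v).
\]
The second bound uses the equation for $Lb$ and $w_1^2\les w_3$. The right sides are uniformly integrable along $L$, and $L$ commutes with $\pr$. By \eqref{frame}, the quantities $\log\varpi$, $e$, $e^{-1}$ and their first $\pr$--derivatives are uniformly bounded. So $\gamma$ is uniformly comparable to $\gz$. Since $\pr_v=\frac12L$ and $\pr_u=\frac12L-\pr_\si$, each $q\in\{\log\varpi,\gamma,b\}$ satisfies
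\[
|q|+|\pr_uq|+|\nz q|\les1,\qquad|\pr_vq|\les e^{-2\tau}+f(v).
\]
Subtracting the model's version of \eqref{frame} and integrating from $\tau=0$, where $v=-u$, gives \eqref{close} for $\log\varpi$ and $\gamma$. For $b$, it follows from $|\check b|\les\ep w_0$.

Restrict $u$ to a compact interval. There $e^{-2\tau}=e^{-u}e^{-v}\leq Cf(v)$ by \eqref{envelope}, and so
\begin{equation}\label{dV}
|\pr_Vq|\leq C\,\frac{f(-\log|V|)}{|V|},
\end{equation}
where $C$ may depend on $f$ and on the interval. This is integrable up to $V=0$. Hence $q$ extends continuously to $V=0$, and we set $q(u,V,y):=q(u,0,y)$ for $V>0$. In these coordinates,
\[
g=-e^{-u}\varpi^2du\,dV+\gamma\big(dy-\tfrac12b\,du,\;dy-\tfrac12b\,du\big).
\]
This is a continuous Lorentzian metric on $\widetilde\UU:=\{u<-\si_0,\ V>-e^u\}\times S$, for which $\{V=0\}$ is null. If $f=Ce^{-a\si}$, then \eqref{dV} reads $|\pr_Vq|\leq C|V|^{a-1}$. This gives the $C^{0,a}$ and $W^{1,p}$ bounds.

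{\bf Step 2.} \emph{Extension of $\MM$.} We claim that a sequence $p_k\in\UU$ with $v(p_k)\to\infty$ cannot converge in $\MM$. Otherwise, $p_k\in I^-(p)$ for some $p\in\MM$ and all large $k$. The integral curve of $-\Lb$ from $p_k$ meets $\Sigma$ at $\si=v(p_k)$. So $J^-(p)\cap\Sigma$ contains points of the closed end with $\si$ arbitrarily large. This is impossible, since $J^-(p)\cap\Sigma$ is compact.

Glue $\widetilde\UU$ to $\MM$ along $\UU$. If a point of $\MM\setminus\UU$ could not be separated from a point of $\widetilde\UU\setminus\UU$, there would be a sequence in $\UU$ which converges in $\MM$ and has $V\to0$. The claim excludes this. The glued manifold is therefore Hausdorff, and it is the required extension.\qed

\appendix
\section{Proof of Theorem \ref{rough}}\label{secapp}
\subsection{Choice of the envelope}
If $c_j\les e^{-aj}$, take $f=Ce^{-a\si}$. If only $\sum c_j<\infty$, take $a=\frac12$ and
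\[
f(\si):=C\sum_{j\geq0}\frac{c_j+2^{-j}}{\cosh\big((\si-j)/16\big)},
\]
which is a frequency envelope in the sense of Tao \cite{Tao}. It is integrable and $|f'|\leq f/16$, so \eqref{envelope} holds. In both cases, for large $C$,
\begin{equation}\label{hyp2}
\|\DD-\DD_0\|_{H^{N+4}([\si,\si+1]\times S)}\leq f(\si).
\end{equation}

\subsection{Extremal throats}
Set $r=e^{-\si}/\cosh\tau$ and $t=e^\si\sinh\tau$. Then
\[
-r^2dt^2+\frac{dr^2}{r^2}=-\frac{du\,dv}{\cosh^2\tau}=-\frac{4\,dU\,dV}{(1+z)^2},\qquad r\,dt+d\log r=(1-\tanh\tau)du=-\frac{2V\,dU}{1+z}.
\]
Replace $y$ by its image under the flow of $k$ at time $-\log r$. Since $k$ preserves $\Theta,\psi,\gamma_0,B$, the only effect is to replace $r\,dt$ by $r\,dt+d\log r$ in $Dy$. We also have $dr\wedge dt=d(r\,dt+d\log r)$. Thus $(g_0,F_0)$ is smooth in $(U,V,y)$ and invariant under boosts. It is a model, with
\[
\varpi_0=\frac{2\sqrt\Theta}{1+z},\qquad\beta=-\frac{4k}{1+z}.
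\]
The slice $\{t=0\}$ is $\{\tau=0\}$. The flow of $k$ consists of isometries of $\gamma_0$, so this change of coordinates alters the norms in \eqref{hyp2} by a bounded factor. Theorem \ref{main} applies.

\subsection{Stationary interiors}
{\bf Step 1.} \emph{Construction of the model.} Choose two future directed null normal fields on $S_-$. Let $U$ and $V$ be the corresponding affine parameters on the two null hypersurfaces which they generate. Extend $U$ and $V$ as optical functions near $S_-$, so that these hypersurfaces are $\{V=0\}$ and $\{U=0\}$. Transport $y$ from $S_-$ along the generators of $\{V=0\}$, and then along those of the level sets of $U$. This gives smooth coordinates in which
\[
g_0=-\varpi_0^2dU\,dV+\gamma_0(dy-P\,dU,\;dy-P\,dU),\qquad P|_{V=0}=0.
\]
The flow of $\xi$ fixes $S_-$ pointwise and rescales the two normals. After exchanging their roles if necessary, we therefore have $\xi=U\pr_U-V\pr_V$.

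The quantities $\varpi_0$, $\gamma_0$ and $UP$ are invariant under this flow. Restricting them to a fixed small $U<0$ shows that they are smooth functions of $(z,y)$, up to $z=0$. Moreover, $UP$ vanishes at $z=0$, so $UP=-\frac12z\beta$ with $\beta$ smooth. Extend the coordinates by the flow to $\{z\leq z_0\}$ for small $z_0$, and rescale so that $z_0=1$. We obtain a model.

Its slice $\{\tau=0\}$ is the orbit of a compact surface. For $z_0$ small, it lies in a slab $\{r_1<r<r_0\}$ with $r_1>r_-$. On this slice, the coordinate $\si$ of the model and that of Definition \ref{definterior} differ by a smooth function of $y$.

{\bf Step 2.} \emph{Propagation across the slab.} Use the wave map gauge relative to $g_0$. The equations become a quasilinear symmetric hyperbolic system for $g-g_0$, its first derivatives, and $F-F_0$. Its coefficients are independent of $\si$, and zero is a solution. The closed slab $\{r_1\leq r\leq r_0\}$ is compact modulo translations in $\si$.

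We apply finite speed of propagation and Cauchy stability \cite{Ta} on windows of a fixed length in $\si$. By \eqref{hyp2}, the solution exists on the part of the slab where $\si$ is large. On each window, $(g-g_0,\,\pr_{\rm all}(g-g_0),\,F-F_0)$ is bounded by $Cf(\si)$ in the spacetime norm $H^{N+3}$, where $\pr_{\rm all}$ denotes all first derivatives. Here we use that the values of $f$ on a window are comparable. By the trace theorem, the data induced on $\{\tau=0\}$ satisfy \eqref{hyp} for large $\si$, with a multiple of $f$.

The proof of Theorem \ref{main} uses the data only for $\si\geq\si_0-1$, so it applies to this hypersurface. Join the resulting region to the part of the slab solution which lies below $\{\tau=0\}$ and in the domain of dependence of a half-cylinder $\{\si>\si_1\}\subset\Sigma$, with $\si_0\gg\si_1$. The union is a future development of that half-cylinder, and so it embeds in $\MM$. The past of a point $p\in\UU$ meets $\Sigma$ at some point with $\si\geq v(p)-C$. Hence Step 2 in the proof of Theorem M4 applies unchanged. This proves Theorem \ref{rough}.\qed

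\end{document}
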